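\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip,geometry,hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\B{\mathcal{B}}
\newcommand\CC{\mathcal{C}}
\newcommand\G{\mathcal{G}}
\newcommand\U{\mathcal{U}}
\newcommand\W{\mathcal{W}}
\newcommand\SQ{\mathcal{S}_Q}
\newcommand\BC{\mathbf{C}}
\newcommand\eps{\epsilon}
\renewcommand\phi{\varphi}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\div{\operatorname{div}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\spt{spt}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\osc{osc}
\DeclareMathOperator\sgn{sgn}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand\thethmx{\Alph{thmx}}
\numberwithin{equation}{part}
\numberwithin{theorem}{part}

\begin{document}

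\title{Optimal regularity of stable codimension 1 integral varifolds near branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q\geq 2$ be an integer, and consider stable codimension 1 integral $n$-varifolds whose classical singularities all have density at least $Q$. Minter and Wickramasekera proved that such a varifold, if close to a disk of multiplicity $Q$, is a $Q$-valued graph obeying generalised-$C^{1,\alpha}$ estimates for some $\alpha(n,Q)>0$. We prove that these estimates hold with $\alpha=1/2$ for all $n$ and $Q$, and that the weak $L^4$ norm of the second fundamental form is bounded by a constant times the height excess. Neither exponent can be improved, for any $n$ or $Q$. The branch points at which the H\"older exponent is attained form an $(n-2)$-dimensional $C^{1,\gamma}$ submanifold, along which the graph has a unique and explicit leading term. At all other branch points the decay is faster by a definite power.
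\end{abstract}

\maketitle
\tableofcontents

\part{Introduction, the main theorem, and notation}
\setcounter{section}{1}

A stable minimal hypersurface can have singular points whose tangent cone is a hyperplane of multiplicity $Q\geq 2$. For $Q=2$, the rate at which a graph approaches this hyperplane was found by Simon and Wickramasekera \cite{SW}: two-valued $C^{1,\alpha}$ minimal graphs are $C^{1,1/2}$. For general $Q$, Minter and Wickramasekera \cite{MW}, building on \cite{Wic}, obtained a graph structure and a power rate of decay whenever there are no classical singularities of density less than $Q$. Their exponent $\alpha(n,Q)$ comes from a compactness argument and is not explicit. Krummel, Minter and Wickramasekera \cite{KMW} have since shown that these branch points form a set of dimension at most $n-2$, and have attached to each a planar frequency in $[1+\alpha,\infty)$.

To our knowledge, the best exponent has not been determined for any $Q\geq3$. One might expect it to deteriorate as $Q$ grows. This does happen in the neighbouring class of stable branched immersions, where the sharp exponent in two dimensions is $1/Q$; see Stanbury \cite{Sta}.

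Here we show that the best exponent in the theorem of \cite{MW} is $1/2$, for every dimension and multiplicity. We also obtain the optimal integrability of the curvature, and describe the branch points responsible for both exponents.

{\bf Guide to the paper:} Theorem~\ref{main} is stated in Section~\ref{sec:main}. Part~\ref{part:known} recalls what we need from \cite{MW} and sets up the blow-up procedure. Theorem~\ref{main} is proved in Part~\ref{part:proof}, and its sharpness in Appendix~\ref{app}.

\subsection{The class $\SQ$ and the known structure theorem}
Fix integers $n,Q\geq2$. Points of $\R^{n+1}=\R\times\R^n$ are written $(t,x)$, and $B_r(x)$ is an open ball in $\R^n$, with $B_r=B_r(0)$. A \emph{classical singularity} of a varifold is a point near which the support consists of three or more $C^{1,\alpha}$ hypersurfaces-with-boundary, meeting only along their common boundary and not all tangent there.

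As in \cite{MW}, $\SQ$ is the class of integral $n$-varifolds $V$ of finite mass in $B^{n+1}_2(0)$, with $0\in\spt\|V\|$, such that:
\begin{itemize}
\item[(S1)] $V$ is stationary;
\item[(S2)] the regular part of $V$ is stable in each ball in which the singular set has dimension at most $n-7$ (is empty, if $n\leq6$);
\item[(S3)] every classical singularity of $V$ has density at least $Q$.
\end{itemize}
We regard a $Q$-valued function as an \emph{ordered} map $u=(u^1\leq\dots\leq u^Q)$ into $\R^Q$. The sum of the multiplicity one varifolds of the graphs of the $u^j$ is denoted by $\mathbf v(u)$.

\begin{theorem}[{\cite[Theorem A]{MW}}]\label{MWA}
There are $\eps,\alpha,C>0$, depending only on $n$ and $Q$, with the following property. Let $V\in\SQ$ satisfy
\begin{equation}\label{hyp}
\frac{\|V\|(B_2^{n+1}(0))}{|B_2|}<Q+\tfrac12,\quad
Q-\tfrac12\leq\frac{\|V\|(\R\times B_1)}{|B_1|}<Q+\tfrac12,\quad
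E^2:=\int_{\R\times B_1}t^2\,d\|V\|<\eps .
\end{equation}
Then $V=\mathbf v(u)$ in $(-1,1)\times B_{1/2}$, where $\sup|u|+\Lip u\leq CE$. Let $S$ be the projection of the singular set to $B_{1/2}$. Off $S$, each $u^j$ is a smooth solution of the minimal surface equation. On $S$, all the $u^j$ agree and the density is $Q$. Moreover $S$ is a disjoint union $\CC\cup\B$, where:
\begin{itemize}
\item near a point of $\CC$ (a classical singularity), $S$ is a $C^{1,\alpha}$ hypersurface contained in $\CC$, and $u$ is $C^{1,\alpha}$ up to it from each side;
\item at a point $y\in\B$ (a branch point), the $u^j$ are differentiable with a common gradient $p_y$.
\end{itemize}
The tangent cone $\BC_y$ at the point $Y$ above $y\in S$ is unique, and for $\rho\leq1/4$ and $y'\in S$,
\begin{equation}\label{MWest}
\begin{gathered}
\rho^{-n-2}\int_{(-1,1)\times B_\rho(y)}\dist^2(X-Y,\spt\|\BC_y\|)\,d\|V\|(X)\leq CE^2\rho^{2\alpha},\\
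\dist_{\mathcal H}\big(\spt\|\BC_y\|\cap B^{n+1}_1(0),\ \spt\|\BC_{y'}\|\cap B^{n+1}_1(0)\big)\leq CE|y-y'|^\alpha .
\end{gathered}
\end{equation}
\end{theorem}

As $E\to0$, these varifolds converge in $(-1,1)\times B_1$ to the disk with multiplicity $Q$, by the constancy theorem. The theorem can therefore be applied in small balls, and we take $u$ to be defined on $B_{3/4}$. For $y\in S$, the cone $\BC_y$ is the graph of
$$\psi_y(h)=\lim_{s\downarrow0}s^{-1}\big(u(y+sh)-u(y)\big).$$

\subsection{The main result: Theorem A}\label{sec:main}
Write $x=(z,x'')\in\mathbb C\times\R^{n-2}$. Let $\R^Q_0=\{a\in\R^Q:\sum_j a^j=0\}$, and let $K\subset\R^Q_0$ be the cone of ordered vectors. The zero set of $\Re z^{3/2}$ divides $\R^n$ into three sectors of angle $2\pi/3$. Given a triple $a=(a_1,a_2,a_3)$ of unit vectors in $\R^Q_0$, set
$$\phi_a(x)=|\Re z^{3/2}|\,a_m\quad\text{on the $m$th sector}.$$
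A \emph{model} is a function $c\,\phi_a(Rx+b)$ with $c>0$, $R\in O(n)$ and $b\in\mathbb C\times\{0\}$. We call $(c,a,R,b)$ its \emph{parameters} and $c$ its \emph{amplitude}. Its zero set consists of an $(n-2)$-dimensional \emph{axis} and three open half-hyperplanes, the \emph{walls}. A model is ordered exactly when all $a_m\in K$.

\begin{thmx}\label{main}
Fix $\gamma\in(0,1/2)$. There are $\eps,\sigma,C>0$, depending only on $n$, $Q$ and $\gamma$, such that the following hold whenever $V\in\SQ$ satisfies \eqref{hyp}.
\begin{itemize}
\item[(i)] \emph{(Optimal H\"older exponent.)} For $y,y'\in S\cap B_{1/2}$ and $|h|<1/4$,
\begin{align}
|u(y+h)-u(y)-\psi_y(h)|&\leq CE|h|^{3/2},\label{A1}\\
\sup_{B_1}|\psi_y-\psi_{y'}|&\leq CE|y-y'|^{1/2}.\label{A2}
\end{align}
In particular, \eqref{MWest} holds with $\alpha=1/2$. If $x,x'\in B_{1/2}$ and the segment $[x,x']$ does not meet $\CC$, then
\begin{equation}\label{A3}
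|Du(x)-Du(x')|\leq CE|x-x'|^{1/2}.
\end{equation}
\item[(ii)] \emph{(Optimal integrability of the curvature.)} The second fundamental form $A$ of the regular part satisfies, for all $\Lambda>0$,
$$\|V\|\big(\{X\in\operatorname{reg}V\cap((-1,1)\times B_{1/2}):\ |A|(X)>\Lambda\}\big)\leq C(E/\Lambda)^4 .$$
\item[(iii)] \emph{(The extremal branch points.)} The set $\B\cap B_{1/2}$ is a disjoint union $\B_{3/2}\cup\B_{>}$. The set $\B_{3/2}$ is relatively open in $\B$ and is an embedded $(n-2)$-dimensional $C^{1,\gamma}$ submanifold. For each $y\in\B_{3/2}$ there is a unique ordered model $\phi_y$, with axis through $0$, such that
$$u(y+h)=u(y)+p_y\cdot h+\phi_y(L_yh)+O(|h|^{3/2+\gamma}),\qquad L_y:=(I+p_y\otimes p_y)^{1/2}.$$
For each $y\in\B_>$ and $|h|<1/4$,
$$|u(y+h)-u(y)-p_y\cdot h|\leq CE|h|^{3/2+\sigma}.$$
\end{itemize}
\end{thmx}

The number $\gamma$ appears only in (iii), so the constants in (i) and (ii) may be taken to depend only on $n$ and $Q$. The restriction in \eqref{A3} is needed because $Du$ jumps across $\CC$. For every $n$ and $Q$, Appendix~\ref{app} gives examples in which (i) fails for every larger exponent and $A\notin L^4$.

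{\bf Remark (Earlier work):} When $Q=2$, the exponent $1/2$ is due to \cite{SW}, and Krummel and Wickramasekera \cite{KW} proved that the branch set is a real analytic submanifold near points of order $3/2$. That case is special because the classical singularities are immersed. For $Q\geq3$ they need not be, and the vectors $a_1,a_2,a_3$ in a model are not assumed to be related. We know of no previous proof of (ii), even for $Q=2$. For area minimisers mod $2Q$, an orientation condition excludes branch points of order less than $2$; see \cite{DHMSS} and the discussion in \cite{KMW}.

{\bf Remark (What is not proved):} We do not find the best $\sigma$, and we do not prove uniqueness of the leading term at points of $\B_>$. Nor do we prove a pointwise bound for $A$ in terms of the distance to $\B$ alone.

\subsection{A brief discussion of the proof of Theorem A}
The average-free part of a blow-up takes values in $K$ and is harmonic off its zero set. If it is homogeneous, it points in a single direction on each nodal domain. This reduces the classification of low frequencies to a scalar problem about segregated configurations. For these, the frequency gap $(1,3/2)$ is due to Soave and Terracini \cite{ST}; see also Ognibene and Velichkov \cite{OV}, who classify the case of equality. Proposition~\ref{classify} adapts their argument. The parity argument in Lemma~\ref{persist} also appears in \cite{OV}.

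Iterating the gap yields only exponents below $1/2$. To reach the endpoint we prove an improvement of flatness near the models, by a linearisation in the tradition of Simon \cite{Sim}. Related results for triple junctions in minimisation problems are proved in \cite{OV} and \cite{DSS}. Our problem is nonlinear, has a vector of unknowns in each sector, and comes with no minimising property. The main difficulty is to exclude concentration at the axis, which we do with a second blow-up and two Liouville theorems.

Conclusion (ii) follows by an induction on scales, in the spirit of Caffarelli's $W^{2,p}$ estimates \cite{Caf} and of the weak $L^7$ curvature bound of Naber and Valtorta \cite{NV} for area minimising hypersurfaces.

\subsection{Notation}
We identify $c\in\R$ with $(c,\dots,c)\in\R^Q$; affine functions $\ell$ are always scalar. For $U:\Omega\to\R^Q$, write $U_a=Q^{-1}\sum_jU^j$, $U_f=U-U_a$ and $\Lip U=\max_j\Lip U^j$. The \emph{excess} is
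$$e_U(x,r)=r^{-1}\inf_\ell\sup_{B_r(x)}|U-\ell|.$$
We let $\osc_U(x,r)$ be the diameter of the set of all gradients $DU^j(x')$, where $1\leq j\leq Q$ and $x'\in B_r(x)$ is a point of differentiability.

We put $s^\pm=\max\{\pm s,0\}$ and fix $\beta=7/8$. Finally, $\W$ is the set of functions
$$\psi(x)=a_+(x\cdot\nu)^++a_-(x\cdot\nu)^-$$
with unit vectors $\nu\in\R^n$ and $a_\pm\in K$. Unless stated otherwise, constants depend only on $n$, $Q$ and $\gamma$.

\part{Previously known results for $\SQ$, and blow-ups}\label{part:known}
\setcounter{section}{2}\setcounter{subsection}{0}\setcounter{equation}{0}

\subsection{Varifolds in $\SQ$ near a classical cone of small slope}
Let $\BC$ be the graph of a $Q$-valued function which vanishes on $\{x_1=0\}$ and is linear on each side, and suppose that $\BC$ is not supported on a hyperplane. Its spine is $\{t=x_1=0\}$. Set
$$D_{V,\BC}^2=\int_{\R\times B_1}\dist^2(X,\spt\|\BC\|)\,d\|V\|+\int_{(\R\times B_{1/2})\cap\{t^2+x_1^2\geq 16^{-2}\}}\dist^2(X,\spt\|V\|)\,d\|\BC\|.$$

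\begin{thmx}[{\cite[Theorem 2.1]{MW}}]\label{fine}
There is $\eps_0(n,Q)>0$ with the following property. Suppose $V\in\SQ$ satisfies \eqref{hyp} with $\eps=\eps_0$, has density at least $Q$ at $0$, and satisfies
$$D^2_{V,\BC}<\eps_0E^2,\qquad E^2<\tfrac32\inf_P\int_{\R\times B_1}\dist^2(X,P)\,d\|V\|,$$
where $P$ ranges over the hyperplanes containing the spine. Then over $B_{1/2}$ the singular set consists of classical singularities, and is the graph over the spine of a map $(t,x_1)=(g_1,g_2)$ with
$$\|g_1\|_{C^{1,\beta}}\leq CD_{V,\BC},\qquad \|g_2\|_{C^{1,\beta}}\leq CD_{V,\BC}/E .$$
On each side of its projection, $\|u\|_{C^{1,\beta}}\leq CE$.
\end{thmx}

\subsection{Normalised graphs}
Let $\G(\Omega)$ be the set of ordered Lipschitz maps $u:\Omega\to\R^Q$ such that $\mathbf v(u)$ satisfies (S1)--(S3) in $\R\times\Omega$ and all the sheets meet at each singular point. We only consider $\Lip u\leq\lambda_0$, for a small constant $\lambda_0(n,Q)$. Theorem~\ref{MWA} then applies near each singular point.

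For $0<\lambda\leq\lambda_0$, let $\U_\lambda(\Omega)$ consist of the functions
$$U=\delta^{-1}u\circ L-\ell,$$
where $L$ is linear with $|L-I|\leq\lambda$, $u\in\G(L\Omega)$ has $\Lip u\leq\lambda$, $\delta>0$, and $\ell$ is affine. The sets $S_U,\CC_U,\B_U$ are the preimages under $L$ of the corresponding sets for $u$.

Let $\U_0(\Omega)$ be the set of locally uniform limits of functions $U_k\in\U_{\lambda_k}(\Omega_k)$, where $0<\lambda_k\to0$ and each compact subset of $\Omega$ lies in $\Omega_k$ for large $k$. By a diagonal argument, allowing $\lambda_k=0$ gives no new limits. We call such sequences, with $\lambda_k\geq0$, \emph{blow-up sequences}. All these classes are preserved by positive multiples, addition of affine functions and similarities of the domain.

Suppose $u\in\G(B_1)$ and $\Lip u+|D\ell|+\sup|u-\ell|\leq C\lambda$. A vertical translation and a rotation through an angle $O(\lambda)$ make the graph of $\ell$ horizontal. They carry the graph of $u$ to that of a function $\tilde u$ with $\Lip\tilde u\leq C\lambda$ and
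\begin{equation}\label{tilt}
\tilde u^j\big(x+O(\lambda^2)\big)=(1+|D\ell|^2)^{-1/2}(u^j-\ell)(x).
\end{equation}
Differences of gradients of $u$ and of $\tilde u$ at corresponding points are comparable. We call this operation \emph{tilting}.

\begin{lemma}[Gradient estimate]\label{grad}
If $U\in\U_\lambda(B_{2r}(x))$ with $0\leq\lambda\leq\lambda_0$, then
$$\Lip (U|_{B_r(x)})\leq Cr^{-1}\sup_{B_{2r}(x)}|U|,\qquad \osc_U(x,r)\leq Ce_U(x,2r).$$
In particular, locally bounded blow-up sequences have convergent subsequences.
\end{lemma}

\begin{proof}
The second estimate follows from the first on subtracting an affine function. By scaling, covering and passing to limits, it is enough to treat $U=u-\ell$ with $u\in\G(B_2)$ and $r=1$. Put $m=\sup|U|$, so that $|D\ell|\leq\lambda_0+Cm$. If $m\geq\lambda_0$ there is nothing more to prove.

Otherwise, tilt, and apply Theorem~\ref{MWA} in balls of a fixed small radius centred on the graph. The mass bounds hold because $\tilde u$ is a $Q$-valued function of small height and slope, and the height excess is at most $Cm$.
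\end{proof}

If $\lambda>0$ and $B_d(x)\cap S_U=\emptyset$, the interior estimates for the minimal surface equation give
\begin{equation}\label{interior}
|D^2U^j(x)|\leq Cd^{-1}\operatorname{diam}DU^j(B_d(x)).
\end{equation}

\begin{lemma}[Regularity near a wall]\label{wall}
After decreasing $\lambda_0$, there are $\eta_0,\rho_0>0$ with the following property. Let $U\in\U_\lambda(B_1)$, $0\leq\lambda\leq\lambda_0$, and suppose $\sup_{B_1}|U-\psi|\leq\eta_0$ for some $\psi\in\W$. Then in $B_{\rho_0}$ the zero set of $U_f$ is a graph over $\nu^\perp$, with slope at most $1/10$ and $C^{1,\beta}$ norm at most $C$. On each side, $\|U\|_{C^{1,\beta}}\leq C$, and $DU$ is within $1/10$ of the gradient of the corresponding linear piece of $\psi$. If $\lambda>0$, this graph is $S_U\cap B_{\rho_0}$ and is contained in $\CC_U$.
\end{lemma}

\begin{proof}
Let $\lambda>0$, and write $o(1)$ for quantities which tend to zero with $\eta_0+\lambda_0$. Since $\Lip u\leq\lambda$, we have $\delta+\delta|D\ell|\leq C\lambda$. Undoing $L$ and tilting, we obtain $\tilde u$ with $|\tilde u/\delta-\psi|=o(1)$ on $B_{3/4}$.

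The function $\psi^Q$ has a corner, since $a_\pm^Q\geq c(Q)>0$. By \eqref{interior}, $\tilde u$ must therefore have a singular point at distance $o(1)$ from the origin. Centre the varifold there and dilate by $4$. Then $E$ is comparable to $\delta$, and $D_{V,\BC}=o(1)\delta$ for $\BC=\mathbf v(\delta\psi)$. Since $\psi_a=0$, we have $|\psi-\ell'|^2\geq|\psi|^2$ for every scalar function $\ell'$. Hence the horizontal plane is optimal up to a factor $1+o(1)$, and Theorem~\ref{fine} applies.

Undoing the tilt gives the $C^{1,\beta}$ bounds. The $C^1$ closeness follows by interpolation, and it shows that $|U_f|$ is comparable to the distance from the graph. The case $\lambda=0$ follows by passing to the limit, after halving $\eta_0$.
\end{proof}

We call $B_r(y)$ a \emph{wall ball of slope $s>0$} for $U$ if $(sr)^{-1}(U-\ell)(y+r\,\cdot)$ satisfies the hypothesis of Lemma~\ref{wall} for some affine $\ell$. In that case $s\leq Ce_U(y,r)$.

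\subsection{The variational equations}
We say that $U\in\U_\lambda(\Omega)$, $\lambda>0$, has \emph{defect at most $\omega$} if there is a smooth $F:\R^n\to\R$, with $|D^2F-I|\leq\omega$ on the convex hull of the values of the $DU^j$, such that weakly
\begin{equation}\label{EL}
\begin{gathered}
\div DF(DU^j)=0\ \text{ in }\Omega\setminus S_U,\qquad \sum_j\div DF(DU^j)=0\ \text{ in }\Omega,\\
\sum_{i,j}D_i\big(F(DU^j)\delta_{ik}-F_{p_i}(DU^j)D_kU^j\big)=0\ \text{ in }\Omega,\quad 1\leq k\leq n.
\end{gathered}
\end{equation}
For $u\in\G$ these equations hold with $F=\Phi$, where $\Phi(p)=\sqrt{1+|p|^2}$. The last two express stationarity under vertical and horizontal vector fields depending only on $x$. For $U=\delta^{-1}u\circ L-\ell$ they consequently hold with
\begin{equation}\label{integrand}
F(p)=c\,\delta^{-2}\,\Phi\big(\delta L^{-T}(p+D\ell)\big)
\end{equation}
for any $c>0$. Thus the defect is at most $C\lambda$. It is unchanged by multiples, addition of affine functions and similarities.

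At a branch point $y$ we can do better. Take $L=L_y^{-1}$ and $c=\Phi(p_y)$, and note that $\Phi(p_y)L_yD^2\Phi(p_y)L_y=I$. It follows that on any open set
\begin{equation}\label{smalldefect}
u(y+L_y^{-1}\,\cdot)\ \text{ has defect at most }\ C\sup_j\sup|Du^j-p_y|,
\end{equation}
the supremum being taken over the corresponding set.

Suppose now that $U$ has defect at most $\omega\leq1$, and that $|DU|\leq M$; in this paragraph $C$ depends on $M$. Adding an affine function to $F$, we can write $F=\frac12|p|^2+F_0$, where $F_0$ and its first two derivatives are bounded by $C\omega$ on the convex hull. With $G^j=-DF_0(DU^j)$, we obtain
\begin{equation}\label{almost}
\Delta U^j=\div G^j\ \text{ off }S_U,\qquad \Delta U_a=\div G_a\ \text{ in }\Omega,\qquad |G|\leq C\omega .
\end{equation}
Also $[G^j]_{C^{0,\beta}}\leq\omega[DU^j]_{C^{0,\beta}}$ on any set. Along $\CC_U$, let $\mathbf n$ be a unit normal. The tangential derivatives of all the sheets agree there. The last two equations in \eqref{EL} therefore show that the jumps of $\sum_jD_{\mathbf n}U^j$ and of $\sum_j(D_{\mathbf n}U^j)^2$ are $O(\omega)$. Hence
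\begin{equation}\label{jump}
\text{the jump of }|D_{\mathbf n}U_f|^2\text{ across }\CC_U\text{ is at most }C\omega .
\end{equation}

\subsection{Blow-ups and their initial properties}
The facts in this section are essentially contained in \cite{MW}. Let $U\in\U_0(\Omega)$, with $\Omega$ connected, and put $v=U_f$. By \eqref{almost}, $U_a$ is harmonic and $v$ is harmonic where it is nonzero. Moreover, for compactly supported smooth $\zeta$ and $X$,
\begin{equation}\label{identities}
\int\zeta|Dv|^2=-\int\sum_jv^jDv^j\cdot D\zeta,\qquad
\int|Dv|^2\div X=2\int\sum_{i,j,k}D_iv^jD_kv^jD_iX^k .
\end{equation}
To see the first identity, test $\Delta v^j=0$ with $\zeta\sgn(v^j)(|v^j|-s)^+$ and let $s\downarrow0$. For approximating functions $U_k$, the same test in \eqref{almost} gives this identity for $(U_k)_f$, and also for $(U_k)_a$, up to an error tending to zero. So $DU_k\to DU$ strongly in $L^2_{\rm loc}$, and the last equation in \eqref{EL} passes to the limit. Subtracting the corresponding identity for the harmonic function $U_a$ gives the second identity.

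Suppose $v\not\equiv0$, and let $H(x,r)$ be the mean of $|v|^2$ over $\partial B_r(x)$. The following are the standard consequences of \eqref{identities}, due to Almgren \cite{Alm}.
\begin{itemize}
\item[(F1)] The function $|v|^2$ is subharmonic and $H>0$. The frequency $N(x,r)=r\partial_rH/2H$ is non-decreasing in $r$, and is constant only if $v$ is homogeneous about $x$. Its limit $N(x)$ as $r\downarrow0$ is upper semi-continuous. Since $v$ is Lipschitz, $N(x)\geq1$ at the zeros of $v$.
\item[(F2)] If $v$ is homogeneous about $0$, then $N(x)\leq N(0)$. The points where equality holds form a subspace, the \emph{spine}, along which $v$ is invariant.
\item[(F3)] Let $v(x)=0$ and $N(x)<2$, and let $\ell$ be the first order Taylor polynomial of $U_a$ at $x$. As $r\downarrow0$, the functions $H(x,r)^{-1/2}(U-\ell)(x+r\,\cdot)$ subconverge to a nonzero element of $\U_0(\R^n)$, homogeneous of degree $N(x)$. This \emph{tangent map} is average-free, since $U_a-\ell=O(r^2)$ on $B_r(x)$. If $v$ is homogeneous about $0$, the tangent map is invariant along $x$ and along the spine of $v$.
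\end{itemize}
By \eqref{tilt}, $U$ is locally a coarse blow-up in the sense of \cite{MW}, up to a similarity and multiplicative and additive constants. Hence \cite[Appendix A]{MW} gives:
\begin{itemize}
\item[(F4)] The set $\{N>1\}$ has Hausdorff dimension at most $n-2$.
\end{itemize}
For such $U$ we write $S_U=\{v=0\}$, $\CC_U=\{N=1\}$ and $\B_U=\{N>1\}$.

\part{Proof of Theorem A}\label{part:proof}
\setcounter{section}{3}\setcounter{subsection}{0}\setcounter{equation}{0}

We shall twice use the following fact from intersection theory mod 2. If $S$ is a relatively closed $C^1$ hypersurface in a manifold, then a null-homotopic loop transverse to $S$ crosses it an even number of times.

\subsection{Classification of homogeneous blow-ups of degree at most $3/2$}

\begin{prop}[Frequency gap]\label{classify}
Let $v\in\U_0(\R^n)$ be nonzero, average-free and homogeneous of degree $N\leq3/2$. Then either $N=1$ and $v$ is a positive multiple of an element of $\W$, or $N=3/2$ and $v$ is an ordered model.
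\end{prop}

\begin{proof}
We have $v^Q>0$ wherever $v\neq0$, and $v^Q(0)=0$. So $v$ is not harmonic on $\R^n$. As subspaces of codimension at least two are removable for bounded harmonic functions, no such subspace contains the zero set.

If $N=1$, then (F1) and (F2) show that the zero set is the spine, which must be a hyperplane. Thus $v=a_+(x\cdot\nu)^++a_-(x\cdot\nu)^-$, and $|a_+|=|a_-|$ by \eqref{identities}. Combining this with (F3) and Lemma~\ref{wall}, we obtain the following for every $U\in\U_0$. Near a point of frequency $1$, the zero set of $U_f$ is a $C^1$ hypersurface and $U_f$ is $C^1$ up to it from each side. By \eqref{identities}, $|DU_f|$ is continuous across it.

Now let $N>1$. We use induction on the codimension $d$ of the spine. The case $d=1$ cannot occur, as $v$ would be piecewise linear. Let $d\geq2$, and regard $v$ as a function on $\R^d$. At a zero $x\neq0$ we have $N(x)<3/2$, and the tangent maps have larger spines. So $N(x)=1$ by induction. The zero set therefore meets $\mathbb S^{d-1}$ in a nonempty compact $C^1$ hypersurface.

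Let $D$ be a component of its complement in $\mathbb S^{d-1}$. Each $v^j$ solves the Dirichlet eigenvalue problem on $D$ with eigenvalue $N(N+d-2)$. Since $v^Q>0$, this is the first eigenvalue, which is simple. Hence $v=|v|\,a_D$ for a constant unit vector $a_D\in K$, and $|v|$ is harmonic in the cone over $D$.

If $d\geq3$, the sphere is simply connected, so the components can be given signs which alternate across the zero set. The resulting function $\pm|v|$ is $C^1$ across the zero set away from the origin, and is therefore harmonic on $\R^d$. Then $N$ is an integer, a contradiction.

If $d=2$, each component is an arc of length $\pi/N$. So $2N$ is an integer and $N=3/2$. Continuity of $|Dv|$ makes the amplitudes on the three arcs equal.
\end{proof}

In particular, $\B_U=\{N\geq3/2\}$ for $U\in\U_0$ with $U_f\not\equiv0$.

\subsection{Persistence of branch points and a Liouville theorem}

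\begin{lemma}[Persistence]\label{persist}
Let $U_k\to U$ be a blow-up sequence on a connected set $\Omega$, with $U_f\not\equiv0$.
\begin{itemize}
\item[(i)] Each $x\in\CC_U$ is the centre of a ball which, for all large $k$, is a wall ball for $U_k$ of a fixed slope. Each $x\notin\B_U$ has a neighbourhood disjoint from $\B_{U_k}$ for large $k$.
\item[(ii)] If $U=\phi_a$, and the closed discs $D_k=\{|z|\leq\tau,\ x''=x_k''\}$ converge to a disc in $\Omega$, where $\tau>0$, then $D_k$ meets $\B_{U_k}$ for large $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from (F3), Proposition~\ref{classify} and Lemma~\ref{wall}. In (ii), part (i) shows that $\partial D_k$ crosses $S_{U_k}$ transversally, exactly three times. If $D_k$ missed the closed set $\B_{U_k}$, then $S_{U_k}$ would be a relatively closed $C^1$ hypersurface in a neighbourhood of $D_k$. The number of crossings would then be even.
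\end{proof}

\begin{lemma}[Liouville theorem]\label{liouville}
If $U\in\U_0(\R^n)$ and $U-\phi_a$ is bounded, then $U_f=\phi_a$.
\end{lemma}

\begin{proof}
The functions $R^{-3/2}U(R\,\cdot)$ converge to $\phi_a$ as $R\to\infty$. By Lemma~\ref{persist} there is a point $x\in\B_U$, and $N(x)\geq3/2$. On the other hand $H(x,r)=O(r^3)$ as $r\to\infty$, so $N(x,r)\leq3/2$ for all $r$. Thus $U_f$ is homogeneous of degree $3/2$ about $x$, and comparison with the limit at infinity gives $U_f=\phi_a(\cdot-x)$. This differs from $\phi_a$ by a bounded function only if $x$ lies on the axis.
\end{proof}

\subsection{Linearisation about a model}
Let $J:\Omega\setminus\{\phi_a=0\}\to\R^Q_0$ be harmonic. On the $m$th sector write $J=J^\parallel a_m+J^\perp$, with $J^\perp\perp a_m$. We call $J$ a \emph{Jacobi field} of $\phi_a$ if:
\begin{itemize}
\item $J^\perp$ tends to zero at the walls;
\item $J^\parallel\sgn\Re z^{3/2}$ extends harmonically across each wall, for either local branch of $z^{3/2}$.
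\end{itemize}
Then $|J|$ extends continuously to the complement of the axis.

\begin{lemma}[Expansion of Jacobi fields]\label{expand}
Let $J$ be a Jacobi field in $B_1$ with $|J|\leq1$. Then $|J-J_0|\leq C|x|^2$ in $B_{1/2}$, where
$$J_0^\parallel\sgn\Re z^{3/2}=\Re\big((\xi_0+\xi\cdot x'')z^{1/2}+\xi' z^{3/2}\big),\qquad J_0^\perp=|\Re z^{3/2}|\,b_m\ \text{ on the $m$th sector}.$$
The coefficients $\xi_0,\xi'\in\mathbb C$, $\xi\in\mathbb C^{n-2}$ and $b_m\in\R^Q_0\cap a_m^\perp$ are bounded by $C$. In particular, a bounded Jacobi field on $\R^n$ is zero.
\end{lemma}

\begin{proof}
Substitute $z=\zeta^2$. Laplace's equation becomes $\mathcal Lf=0$, where $\mathcal L=\Delta_\zeta+4|\zeta|^2\Delta_{x''}$. By a logarithmic cut-off in $\zeta$, a bounded solution away from $\{\zeta=0\}$ is a distributional solution across this set. The operator $\mathcal L$ is hypoelliptic \cite{Hor}, so such a solution is smooth, with interior bounds on all derivatives in terms of $\sup|f|$.

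Apply this first to $f=J^\parallel\sgn\Re\zeta^3$, which is odd in $\zeta$. Taylor's theorem gives
$$f=\Re\big((\xi_0+\xi\cdot x'')\zeta\big)+P(\zeta)+O(|x|^{5/2}),$$
with $P$ a homogeneous cubic. Since $\Delta_\zeta f=O(|\zeta|^2)$, the cubic is harmonic, so $P=\Re(\xi'\zeta^3)$.

Next, a sector lifts to a wedge of angle $\pi/3$ in the $\zeta$-plane. Extend $J^\perp$ from this wedge by odd reflections. The result is a bounded solution which vanishes on the three hyperplanes $\{\Re\zeta^3=0\}$. It therefore equals $b(x'')\Re\zeta^3+O(|\zeta|^4)$ with $b$ smooth. This proves the expansion.

In particular $|J|\leq C|x|^{1/2}$. The last assertion follows on applying this to $J(R\,\cdot)$ and letting $R\to\infty$.
\end{proof}

\begin{lemma}[Convergence away from the axis]\label{linearise}
Let $U_k$ be a blow-up sequence on $\Omega$ with $\lambda_k>0$, and let $\phi_k$ be models with parameters converging to $(1,a,I,0)$. Suppose that $|U_k-\phi_k|\leq M\eps_k$, where $0<\eps_k\to0$, and that $U_k$ has defect at most $\omega_k=o(\eps_k)$. Then along a subsequence
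$$J_k:=\eps_k^{-1}\big((U_k)_f-\phi_k\big)$$
converges locally uniformly in $\Omega\setminus\{\phi_a=0\}$ to a Jacobi field $J$ with $|J|\leq M$. Moreover, $\limsup|J_k(x_k)|\leq|J|(x)$ whenever $x_k\to x$ and $x\in\Omega$ is not on the axis.
\end{lemma}

\begin{proof}
Write $v_k=(U_k)_f$. Inside the sectors, \eqref{almost} shows that $J_k$ is locally within $o(1)$ of a harmonic function, which gives the convergence there.

Fix a small ball $B$ centred on a wall. We shrink $B$ when necessary, and allow constants to depend on $B$ and $M$. By Lemmas~\ref{persist} and \ref{wall}, the sets $S_k=S_{U_k}\cap B$ are uniformly $C^{1,\beta}$ graphs converging to the wall. They divide $B$ into two parts $B_k^\pm$, on which $U_k$ is uniformly $C^{1,\beta}$.

In $B$ we have $\phi_k=a_{k,+}Y_k^++a_{k,-}Y_k^-$, where $a_{k,\pm}$ are unit vectors and $Y_k$ is harmonic with gradient bounded away from zero. On $B_k^\pm$ write
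$$v_k=\pm w_k\,a_{k,\pm}+v_k^\perp,\qquad v_k^\perp\perp a_{k,\pm}.$$
Both $w_k$ and $v_k^\perp$ vanish on $S_k$. By the $C^1$ closeness in Lemma~\ref{wall}, the derivative of $w_k$ in the direction normal to the wall is bounded below by a positive constant. Thus $\pm w_k>0$ on $B_k^\pm$, and
\begin{equation}\label{split}
|v_k-\phi_k|\leq|w_k-Y_k|+|v_k^\perp|\leq C\eps_k .
\end{equation}
The second inequality is immediate where $w_k$ and $Y_k$ have the same sign. The other points lie between $S_k$ and $\{Y_k=0\}$. These two graphs are at most $C\eps_k$ apart, because $|Y_k|\leq M\eps_k$ on $S_k$. So $|v_k|+|Y_k|\leq C\eps_k$ at those points.

On each side, $v_k^\perp$ vanishes on $S_k$, and its Laplacian is the divergence of a field of $C^{0,\beta}$ norm $O(\omega_k)$. The boundary Schauder estimate \cite[Corollary 8.36]{GT} gives $\|v_k^\perp\|_{C^{1,\beta}}\leq C\eps_k$ on each side. Hence $v_k^\perp/\eps_k$ converges uniformly to $J^\perp$, which vanishes on the wall.

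It also follows that $|D_{\mathbf n}v_k|^2=(D_{\mathbf n}w_k)^2+O(\eps_k^2)$ on each side of $S_k$. By \eqref{jump}, the jump of $D_{\mathbf n}w_k$ is $O(\omega_k+\eps_k^2)$. Thus in all of $B$,
$$\Delta(w_k-Y_k)=\div G_k+g_k\,\mathcal H^{n-1}|_{S_k},\qquad \sup|G_k|+\sup|g_k|=o(\eps_k).$$
The Newtonian potential of the right hand side is uniformly $o(\eps_k)$. So $(w_k-Y_k)/\eps_k$ converges uniformly to a harmonic function, which equals $\pm J^\parallel$ on the two sides of the wall. Therefore $J$ is a Jacobi field. The last assertion follows from the first inequality in \eqref{split}.
\end{proof}

\subsection{An $\eps$-regularity theorem near a model}

\begin{prop}[Improvement of flatness]\label{improve}
There are $\theta\in(0,1/8)$, $\eps_1>0$ and $C$ with the following property. Let $0<\eps\leq\eps_1$. Let $U\in\U_{\eps_1}(B_1)$ have defect at most $\eps_1\eps$, with $0\in\B_U$. Suppose that $\sup_{B_1}|U-\phi|\leq\eps$, where $\phi$ is a model with amplitude in $[1/2,2]$ and axis meeting $B_{1/2}$.

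Then there are an affine function $\ell$ with $\sup_{B_1}|\ell|\leq C\eps$, and a model $\phi'$ with parameters within $C\eps$ of those of $\phi$ and axis meeting $B_{\theta/2}$, such that
$$\sup_{B_\theta}|U-\ell-\phi'|\leq\theta^{3/2+\gamma}\eps .$$
\end{prop}

\begin{proof}
Consider sequences $U_k,\phi_k,\eps_k$ satisfying the hypotheses with $1/k$ in place of $\eps_1$. It suffices to prove the conclusion along a subsequence, with $\theta$ and $C$ independent of the sequences. We may assume that the parameters of $\phi_k$ converge. By Lemma~\ref{persist}(i), the limit axis contains $0$. After a rotation and multiplication by a constant, the limit parameters are $(1,a,I,0)$. Let $J$ be given by Lemma~\ref{linearise}, and $J_0$ by Lemma~\ref{expand}.

{\bf Step 1: the new model.} Let $X$ be a Killing field of $\R^n$, with coefficients bounded by $C$, whose $z$-component is $\frac23\big(\xi_0+\xi\cdot x''+i(\Im\xi')z\big)$. Define $\phi_k'$ by making three changes to $\phi_k$:
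\begin{itemize}
\item compose with the flow of $X$ at time $\eps_k$;
\item multiply the amplitude by $1+\eps_k\Re\xi'$;
\item replace $a_{k,m}$ by the unit vector in the direction $a_{k,m}+\eps_kb_m$.
\end{itemize}
Then $|\phi_k'-\phi_k|\leq C\eps_k$ in $B_1$, and $(\phi_k'-\phi_k)/\eps_k\to J_0$ locally uniformly off the zero set of $\phi_a$. Put $J_k'=((U_k)_f-\phi_k')/\eps_k$. Lemma~\ref{linearise}, applied with $\phi_k'$, shows that
\begin{equation}\label{offaxis}
\limsup|J_k'(x_k)|\leq C|x|^2
\end{equation}
whenever $x_k\to x\in B_{1/2}$ and $x$ is not on the axis.

{\bf Step 2: no concentration at the axis.} We claim that $J_k'(x_k)\to0$ if $x_k$ converges to a point of the axis in $B_{1/2}$. We may pass to subsequences freely. Let $q_k$ be the point nearest to $x_k$ on the axis of $\phi_k'$, and set
$$s_k=\max\{|x_k-q_k|,\ \eps_k^{2/3}\}\to0,\qquad \hat\eps_k=\eps_ks_k^{-3/2}\in[\eps_k,1],\qquad \hat x_k=\frac{x_k-q_k}{s_k}.$$
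Let $\hat U_k=s_k^{-3/2}U_k(q_k+s_k\,\cdot)$, and define $\hat\phi_k$ from $\phi_k'$ in the same way. The domains exhaust $\R^n$, and the parameters of $\hat\phi_k$ converge to $(1,a,I,0)$. We have $|\hat U_k-\hat\phi_k|\leq C\hat\eps_k$, the defect of $\hat U_k$ is $o(\hat\eps_k)$, and
$$J_k'(x_k)=\hat\eps_k^{-1}\big((\hat U_k)_f-\hat\phi_k\big)(\hat x_k).$$

Suppose $\hat\eps_k\to0$. Then $\hat x_k$ is at distance $1$ from the axis of $\hat\phi_k$ for large $k$. Lemma~\ref{linearise} applies on $\R^n$ and produces a bounded Jacobi field. This is zero by Lemma~\ref{expand}, so $J_k'(x_k)\to0$.

Suppose instead that $\hat\eps_k$ is bounded below. Then $\hat U_k$ subconverges to some $\hat U\in\U_0(\R^n)$ with $\hat U-\phi_a$ bounded. By Lemma~\ref{liouville}, $\hat U_f=\phi_a$. Since $|\hat x_k|\leq1$, we again have $J_k'(x_k)\to0$.

{\bf Step 3: conclusion.} Step 2 and \eqref{offaxis} give $\limsup\sup_{B_\theta}|J_k'|\leq C\theta^2$ for every $\theta<1/8$. Also $|(U_k)_a|\leq C\eps_k$, so by \eqref{almost} the functions $(U_k)_a/\eps_k$ subconverge locally uniformly to a bounded harmonic function. Let $\ell_k$ be $\eps_k$ times its first order Taylor polynomial at $0$. Then
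$$\limsup\eps_k^{-1}\sup_{B_\theta}|U_k-\ell_k-\phi_k'|\leq C\theta^2 .$$
Choose $\theta$ with $C\theta^2<\theta^{3/2+\gamma}$. The axis of $\phi_k'$ meets $B_{\theta/2}$ for large $k$.
\end{proof}

\begin{theorem}[$\eps$-regularity near a model]\label{Yreg}
For each sufficiently small $\tau>0$ there is $\eta>0$ with the following property. Let $u\in\G(B_1)$ have $\Lip u\leq\eta$, and suppose that $U=(u-\ell)/\delta$ satisfies $\sup_{B_1}|U-\phi_a|\leq\eta$. Then:
\begin{itemize}
\item[(a)] For each $y\in\B\cap B_{1/2}$ there are an affine function $\ell_y$ and an ordered model $\phi_y$, with axis through $0$ and parameters within $\tau$ of $(1,a,I,0)$, such that
$$|U(y+h)-\ell_y(h)-\phi_y(L_yh)|\leq\tau|h|^{3/2+\gamma}\qquad\text{for }|h|\leq1/8 .$$
\item[(b)] In $\{|z|<1/4,\ |x''|<1/4\}$, the set $\B$ is the graph over $\{|x''|<1/4\}$ of a function of $C^{1,\gamma}$ norm at most $C\tau$. Its tangent space at $y$ is $L_y^{-1}$ applied to the axis of $\phi_y$.
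\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{persist} and compactness, if $\eta$ is small then $\B\cap B_{1/2}\subset\{|z|<\tau\}$, and $\B$ meets each disc $\{|z|\leq\tau,\ x''=x_0''\}$ with $|x_0''|\leq1/4$.

Fix $y\in\B\cap B_{1/2}$. Put $\tilde U=U(y+L_y^{-1}\,\cdot)$ and $r_k=\theta^k/4$. Choose $\eps$ small in terms of $\tau$, and then $\eta$ small in terms of $\eps$. We construct affine functions $\ell_k$ and models $\phi_k$, with axes meeting $B_{r_k/2}$, such that
\begin{equation}\label{induct}
\sup_{B_{r_k}}|\tilde U-\ell_k-\phi_k|\leq\eps r_k^{3/2+\gamma}.
\end{equation}
For $k=0$ take $\ell_0=0$ and $\phi_0=\phi_a(y+\cdot)$. Given \eqref{induct} up to index $k$, we apply Proposition~\ref{improve} to $r_k^{-3/2}(\tilde U-\ell_k)(r_k\,\cdot)$, with $\eps r_k^\gamma$ in place of $\eps$. The amplitudes stay in $[1/2,2]$, since they change by at most $C\eps$ in total.

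It remains to check the defect. For $k=0$ it is at most $C\eta$. For $k\geq1$, \eqref{induct} with index $k-1$ and Lemma~\ref{grad} give $\osc_{\tilde U}(0,r_k)\leq Cr_k^{1/2}$. Since $\delta\leq C\eta$, it follows from \eqref{smalldefect} that the defect in $B_{r_k}$ is at most $C\eta r_k^{1/2}\leq\eps_1\eps r_k^\gamma$. So the induction continues.

At the $k$th step the parameters $(c,a,R)$ change by at most $C\eps r_k^\gamma$, and $b$ by at most $C\eps r_k^{1+\gamma}$. Also $|\ell_{k+1}-\ell_k|\leq C\eps r_k^{3/2+\gamma}$ on $B_{r_k}$, and $b\to0$. Summing these geometric series gives (a). The limit model is ordered because $U$ is.

For (b), let $\chi_y=\phi_y(L_y(\cdot-y))$, and let $\Gamma_y\ni y$ be its axis. Take $y,y'\in\B\cap B_{1/2}$ with $\rho=|y-y'|\leq1/100$. Taking average-free parts in (a) gives
$$|\chi_y-\chi_{y'}|\leq C\tau\rho^{3/2+\gamma}\quad\text{in }B_{10\rho}(y).$$
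Corresponding walls of $\chi_y$ and $\chi_{y'}$ are parallel up to an angle $C\tau$. Consider the part of a wall of $\chi_y$ which lies in this ball, at distance at least $4\rho$ from $\Gamma_y$. It is at distance at least $2\rho$ from $\Gamma_{y'}$, so on it $|\chi_{y'}|\geq c\rho^{1/2}\dist(\cdot,\{\chi_{y'}=0\})$. It therefore lies within $C\tau\rho^{1+\gamma}$ of the corresponding wall of $\chi_{y'}$.

Intersecting the hyperplanes which contain two of the walls, we find that $\Gamma_y$ and $\Gamma_{y'}$ are $C\tau\rho^{1+\gamma}$-close in $B_{10\rho}(y)$. Thus $\dist(y',\Gamma_y)\leq C\tau\rho^{1+\gamma}$, and the directions of $\Gamma_y$ and $\Gamma_{y'}$ differ by at most $C\tau\rho^\gamma$. It follows that each of the discs above contains exactly one branch point, and that (b) holds.
\end{proof}

For an open set $\Omega$ on which $U$ is defined and $W\subset\Omega$, write
$$[U]_W=\sup_{\Lambda>0}\Lambda^4\big|\{x\in W\setminus S_U:\ |D^2U(x)|>\Lambda\}\big| .$$
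This quantity is countably subadditive in $W$.

\begin{cor}\label{Ycor}
There are $c_0,\tau>0$ such that the following hold in the setting of Theorem~\ref{Yreg}. Let $x\in B_{1/50}$ and $d=\dist(x,\B)$.
\begin{itemize}
\item[(1)] $e_U(x,r)\leq Cr^{1/2}$ for $d\leq r\leq1/2$, $r>0$.
\item[(2)] If $x\in\CC$, then $B_{c_0d}(x)$ is a wall ball for $U$ with slope comparable to $d^{1/2}$.
\item[(3)] $[U]_{B_{1/100}}\leq C$.
\end{itemize}
\end{cor}

\begin{proof}
Let $y\in\B$ be nearest to $x$. Part (1) follows from (a) at $y$.

For (2), note that $x-y\perp\Gamma_y$ by (b), and that $|\chi_y(x)|\leq\tau d^{3/2}$ since $U_f(x)=0$. So in $B_{c_0d}(x)$ we have $\chi_y=a_+Y^++a_-Y^-$, where $Y$ is smooth and
$$|Y(x)|\leq C\tau d^{3/2},\qquad |DY(x)|\simeq d^{1/2},\qquad |D^2Y|\leq Cd^{-1/2}.$$
Replace $Y$ by $DY(x)\cdot(\,\cdot-x)$ and use (a). After the normalisation in the definition of a wall ball, the error is at most $C(c_0+\tau/c_0)$. This is less than $\eta_0$ if we first choose $c_0$ and then $\tau$ small.

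For (3), let $x\in B_{1/100}\setminus S$ and $d'=\dist(x,S)\leq d$. We claim that
$$|D^2U(x)|\leq Cd^{-1/2}(d/d')^{1-\beta}.$$
If $d'\geq\rho_0c_0d/10$, this follows from (1), Lemma~\ref{grad} and \eqref{interior}. Otherwise it follows from (2) at a nearest point of $S$, Lemma~\ref{wall} and \eqref{interior}.

By (b), the set where $d\simeq2^{-i}$ is covered by $C2^{i(n-2)}$ balls of radius a small fixed multiple of $2^{-i}$. By (2), in each of these $S$ is contained in a Lipschitz graph. So the set where $d\simeq2^{-i}$ and $d'/d\simeq2^{-j}$ has measure at most $C2^{-2i-j}$. On this set $|D^2U|\leq C2^{i/2+j/8}$, which can exceed $\Lambda$ only if $2^{-2i}\leq C\Lambda^{-4}2^{j/2}$. Summing over these $i$, and then over $j\geq0$, gives the bound $C\Lambda^{-4}\sum_j2^{-j/2}$.
\end{proof}

Fix this $\tau$ and the corresponding $\eta$. We call $B_r(x)$ a \emph{branch ball of amplitude $c$} for $u$ if, after an orthogonal change of variables, $c^{-1}r^{-3/2}(u-\ell)(x+r\,\cdot)$ satisfies the hypotheses of Theorem~\ref{Yreg} for some affine $\ell$. In that case $c\leq Cr^{-1/2}e_u(x,r)$.

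\subsection{Proof of Theorem A(i) and (iii)}

\begin{lemma}[Trichotomy]\label{tri}
There are $\lambda_1,\theta_0>0$ with the following property. If $u\in\G(B_1)$, $\Lip u\leq\lambda_1$ and $0\in S$, then for some $\vartheta\in[\theta_0,1/2]$ one of the following holds:
\begin{itemize}
\item[(I)] $B_\vartheta$ is a wall ball;
\item[(II)] $B_\vartheta$ is a branch ball;
\item[(III)] $e_u(0,\vartheta)\leq\frac12\vartheta^{1/2}e_u(0,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $u_k$ is a counterexample with $\lambda_1=\theta_0=1/k$. Choose $\ell_k$ attaining the infimum in $e_{u_k}(0,1)>0$. Along a subsequence, $(u_k-\ell_k)/e_{u_k}(0,1)$ converges to some $U\in\U_0(B_1)$ with $U_f(0)=0$.

If $U_f\equiv0$ or $N(0)>3/2$, then $e_U(0,\vartheta)=o(\vartheta^{1/2})$. So (III) holds for a fixed small $\vartheta$ and all large $k$. Otherwise (F3) and Proposition~\ref{classify} give (I) or (II), again for a fixed $\vartheta$ and all large $k$. In each case we have a contradiction.
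\end{proof}

Now let $u$ be as in Theorem~\ref{main}, with $\eps$ small, and fix $y\in S\cap B_{5/8}$. Start with $R_0=1/8$ and apply Lemma~\ref{tri} to the rescaling of $u$ on $B_{R_k}(y)$. If (III) holds, put $R_{k+1}=\vartheta R_k$ and continue. Then $e_u(y,R_k)\leq CE\,2^{-k}R_k^{1/2}$, and consecutive radii have ratio at least $\theta_0$. There are three possible outcomes.
\begin{itemize}
\item The process stops with a wall ball. Let $r_y$ be its radius. Here $y\in\CC$.
\item The process stops with a branch ball, necessarily of amplitude at most $CE$. Let $r_y=c_0\dist(y,\B)$, and apply Corollary~\ref{Ycor}(1) and (2).
\item The process never stops. Let $r_y=0$. Defining $\sigma$ by $\theta_0^\sigma=1/2$, we get
\begin{equation}\label{fast}
e_u(y,r)\leq CEr^{1/2+\sigma}\quad\text{for }0<r\leq1/8 .
\end{equation}
In particular $y\in\B$.
\end{itemize}
In all cases, Lemma~\ref{grad} and the bound $\Lip u\leq CE$ give
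\begin{equation}\label{key}
\osc_u(y,r)\leq CEr^{1/2}\quad\text{for all }r>0\text{ with }r\geq\rho_0r_y/2 ,
\end{equation}
where balls are intersected with $B_{3/4}$. If $r_y>0$, then $B_{r_y}(y)$ is a wall ball of slope $s\leq CEr_y^{1/2}$. By Lemma~\ref{wall}, for two points of $B_{\rho_0r_y}(y)$ at distance $\rho$, and on the same side of $S$, the gradients differ by at most
\begin{equation}\label{side}
Cs(\rho/r_y)^\beta\leq CE\rho^{1/2}.
\end{equation}
In this ball the normals to $S$ at points a distance $\rho$ apart differ by at most $C(\rho/r_y)^\beta$, and the jump of $Du$ across $S$ is at most $Cs$.

\begin{proof}[Proof of Theorem \ref{main}(i)]
The gradients of $\psi_y$ are gradients of $u$ at $y$, or limits of nearby gradients. Therefore
\begin{equation}\label{trivial}
|u(y+h)-u(y)-\psi_y(h)|\leq C|h|\osc_u(y,2|h|).
\end{equation}
With \eqref{key}, this proves \eqref{A1} when $|h|\geq\rho_0r_y/2$. For smaller $h$, use Taylor's theorem on the side of $S$ containing $y+h$, together with \eqref{side}. The linear function so obtained agrees with $\psi_y(h)$ unless $y+h$ lies between $S$ and its tangent plane at $y$. In that case the discrepancy is at most $Cs|h|(|h|/r_y)^\beta\leq CE|h|^{3/2}$.

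For \eqref{A2}, let $\rho=|y-y'|$. If $\rho\geq\rho_0r_y/2$, the left hand side is at most $C\osc_u(y,2\rho)$, and we use \eqref{key}. Otherwise both points lie in the same wall ball. Then \eqref{side}, with the bounds on the normals and the jump, gives \eqref{A2}.

For \eqref{A3}, let $\rho=|x-x'|$ and $d=\dist(x,S)$. If $d\geq1/16$, use \eqref{interior} and $\Lip u\leq CE$. Otherwise let $y\in S$ be nearest to $x$. If $d+\rho<\rho_0r_y/2$, the segment lies on one side of $S$ in the wall ball, and \eqref{side} applies.

In the remaining case, \eqref{key} gives $\osc_u(y,2(d+\rho))\leq CE(d+\rho)^{1/2}$. This suffices if $\rho\geq d/2$. If $\rho<d/2$, then \eqref{interior} gives $|D^2u|\leq CEd^{-1/2}$ on the segment, and $\rho d^{-1/2}\leq\rho^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $\B_{3/2}$ be the set of $y\in\B\cap B_{1/2}$ at which $u(y+h)-u(y)-p_y\cdot h$ is not $o(|h|^{3/2})$. Let $\B_>$ consist of the other points of $\B\cap B_{1/2}$.

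At a branch point the process above cannot stop with a wall ball. If it never stops, then \eqref{fast}, \eqref{trivial} and Lemma~\ref{grad} give the stated decay, and $y\in\B_>$.

If it stops with a branch ball, Theorem~\ref{Yreg}(a) gives the stated expansion at $y$ and at all nearby branch points. These therefore lie in $\B_{3/2}$, and they form a $C^{1,\gamma}$ submanifold by Theorem~\ref{Yreg}(b). The function $\phi_y\circ L_y$ is the limit of $r^{-3/2}u_f(y+r\,\cdot)$ as $r\downarrow0$, so it is unique.
\end{proof}

\subsection{Proof of Theorem A(ii)}

\begin{lemma}[Covering lemma]\label{cover}
There are $\lambda_2,C_*>0$ with the following property. If $u\in\G(B_1)$ and $\Lip u\leq\lambda_2$, there is a countable family of balls $B_{r_i}(x_i)\subset B_1$ such that
$$\sum_ir_i^{n-4}e_u(x_i,r_i)^4\leq\tfrac12e_u(0,1)^4,\qquad
[u]_{B_{1/2}\setminus\bigcup_iB_{r_i/2}(x_i)}\leq C_*\,e_u(0,1)^4 .$$
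\end{lemma}

\begin{proof}
Suppose $u_k$ is a counterexample with $\lambda_2=1/k$ and $C_*=k$. Then $e_{u_k}(0,1)>0$. Normalise as in Lemma~\ref{tri}, to obtain $U_k\to U\in\U_0(B_1)$ with $|U_k|\leq1$ and $e_{U_k}(0,1)=1$. Both inequalities are homogeneous, so it suffices to establish them for $U_k$, for large $k$, with a constant independent of $k$.

{\bf Case 1: $U_f\not\equiv0$.} For $m\geq2$ let $\Sigma_m=\overline B_{1/2}\cap\{N\geq3/2+1/m\}$. By (F1) and the harmonicity of $U_a$, we have $e_U(x,r)\leq Cr^{1/2+1/m}$ for $x\in\Sigma_m$ and $r\leq1/8$. Thus
$$r^{n-4}e_U(x,r)^4\leq Cr^{n-2+4/m}.$$
By (F4), we can cover $\Sigma_m$ by balls $B_{r_i/2}(x_i)$, with $x_i\in\Sigma_m$ and $r_i\leq1/8$, such that $\sum r_i^{n-4}e_U(x_i,r_i)^4\leq2^{-m-1}$. The total over all $m$ is at most $1/4$.

Every other point $x\in\overline B_{1/2}$ has a neighbourhood $W$ on which $[U_k]_W$ is bounded independently of $k$, for $k$ large:
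\begin{itemize}
\item If $U_f(x)\neq0$, this follows from \eqref{interior}.
\item If $N(x)=1$, Lemmas~\ref{persist} and \ref{wall} and \eqref{interior} give $|D^2U_k|\leq C_x\dist(\cdot,S_{U_k})^{-1/8}$ near $x$. This is bounded in $L^4$, since $S_{U_k}$ is locally a Lipschitz graph.
\item If $N(x)=3/2$, then by (F3) and Proposition~\ref{classify} some fixed ball about $x$ is a branch ball for $u_k$, and we apply Corollary~\ref{Ycor}(3).
\end{itemize}
Pass to a finite subcover of $\overline B_{1/2}$. For the finitely many balls $B_{r_i}(x_i)$ retained, $e_{U_k}(x_i,r_i)\to e_U(x_i,r_i)$. This gives both inequalities for large $k$.

{\bf Case 2: $U_f\equiv0$.} Fix a large $k$, and drop it from the notation for excess and oscillation. Let $w=U_k^Q-U_k^1\geq0$, so that $|(U_k)_f|\leq Cw$ and $m_k:=\sup_{B_{7/8}}w\to0$. For $y\in S_{U_k}\cap B_{5/8}$ define
$$s(y)=\sup\Big\{r\in(0,1/8]:\ \sup_{B_r(y)}w\geq r^2\Big\}\leq m_k^{1/2},$$
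with $s(y)=0$ if there is no such $r$. Then $\sup_{B_r(y)}w\leq r^2$ for $s(y)\leq r\leq1/8$, with equality at $r=s(y)$ if $s(y)>0$.

{\bf Step 1.} We claim that
\begin{equation}\label{quad}
e(y,r)\leq Cr\qquad\text{for }s(y)\leq r\leq1/8,\ r>0 .
\end{equation}
Let $\omega_k\to0$ bound the defect. By Lemma~\ref{grad} and \eqref{almost}, $(U_k)_a$ is within $C\omega_kr\,e(y,r)$ of a harmonic function on $B_{r/2}(y)$. So if $\vartheta\leq1/4$ and $\vartheta r\geq s(y)$, then
$$e(y,\vartheta r)\leq C(\vartheta+\omega_k/\vartheta)\,e(y,r)+C\vartheta r .$$
Fix $\vartheta$ so that the coefficient of $e(y,r)$ is at most $\frac12\vartheta^{3/4}$ for large $k$. Iteration gives the weaker bound $e(y,r)\leq Cr^{3/4}$ in the range of \eqref{quad}.

Now fix $r\leq1/32$ in this range, and let $p$ be a value of $DU_k^1$ in $B_r(y)$. By the weaker bound and Lemma~\ref{grad},
$$|DU^j_k(x)-p|\leq C\max\{|x-y|,r\}^{3/4}\quad\text{in }B_{1/16}(y).$$
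The integrand \eqref{integrand}, with $c=1$ and $L=I$, has third derivatives bounded by $C$. Expanding the second equation in \eqref{EL} about $p$, we get
$$\div\big(D^2F(p)\,D(U_k)_a\big)=\div G,\qquad |G(x)|\leq C\max\{|x-y|,r\}^{3/2}.$$
This equation has constant coefficients. So in $B_{1/16}(y)$, the function $(U_k)_a$ is a bounded solution of the homogeneous equation plus the convolution of $G$ with the gradient of the fundamental solution.

On $B_r(y)$, the part of $G$ in $B_{2r}(y)$ contributes $O(r^{5/2})$. The remaining part contributes a function whose Hessian is at most $C\int_{B_1}|x|^{-n-1+3/2}\,dx\leq C$. Thus $(U_k)_a$ is within $Cr^2$ of an affine function on $B_r(y)$. Since $w\leq r^2$ there, \eqref{quad} follows. For $r>1/32$ it is trivial.

{\bf Step 2.} Subtracting the equations for $U_k^Q$ and $U_k^1$ gives $\div(\mathsf MDw)=0$ in $\{w>0\}$, where
$$\mathsf M=\int_0^1D^2F(DU_k^1+tDw)\,dt,\qquad |\mathsf M-I|\leq\omega_k .$$
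Since $w\geq0$, the distribution $\mu=\div(\mathsf MDw)$ is a non-negative measure on $B_1$. Caccioppoli's inequality gives $\mu(B_{3/4})\leq Cm_k$.

There is $c>0$ such that, for large $k$,
$$\mu(B_{2s(y)}(y))\geq c\,s(y)^n\quad\text{whenever }s(y)>0 .$$
Indeed, by \eqref{quad} and Lemma~\ref{grad}, the functions $s(y)^{-2}w(y+s(y)\,\cdot)$ are uniformly Lipschitz on $B_2$. If the bound failed along a subsequence, they would subconverge to a non-negative harmonic function which vanishes at $0$ and has supremum $1$ on $B_1$. This is impossible.

By Vitali's lemma there are disjoint balls $B_{2s(y_i)}(y_i)$ such that the balls $B_{10s(y_i)}(y_i)$ cover all the $B_{2s(y)}(y)$. Take $x_i=y_i$ and $r_i=20s(y_i)$. By \eqref{quad},
$$\sum_ir_i^{n-4}e(x_i,r_i)^4\leq C\sum_is(y_i)^n\leq C\mu(B_{3/4})\leq Cm_k\to0 .$$

Finally, let $x\in B_{1/2}\setminus S_{U_k}$ lie outside all the $B_{r_i/2}(x_i)$, and put $d=\dist(x,S_{U_k})$. If $d\geq1/32$, then $|D^2U_k(x)|\leq C$ by \eqref{interior}. Otherwise a nearest point $y\in S_{U_k}$ satisfies $d\geq2s(y)$. By \eqref{interior}, Lemma~\ref{grad} and \eqref{quad},
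$$|D^2U_k(x)|\leq Cd^{-1}e(y,4d)\leq C .$$
So both inequalities hold for large $k$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
For $\kappa\in(0,1/4)$, let $M(\kappa)$ be the least constant such that
$$[u]_{\{x\in B_{1/2}\,:\,\dist(x,S)>\kappa\}}\leq M(\kappa)\,e_u(0,1)^4$$
for all $u\in\G(B_1)$ with $\Lip u\leq\lambda_2$. It is finite by \eqref{interior} and Lemma~\ref{grad}.

Apply Lemma~\ref{cover} to such a function $u$. The rescalings $r_i^{-1}u(x_i+r_i\,\cdot)$ belong to the same class, and rescaling increases distances to the singular set. Hence the part of the above set in $B_{r_i/2}(x_i)$ contributes at most $M(\kappa)r_i^{n-4}e_u(x_i,r_i)^4$. Summing, we obtain
$$M(\kappa)\leq C_*+\tfrac12M(\kappa).$$
So $M(\kappa)\leq2C_*$, and letting $\kappa\downarrow0$ gives $[u]_{B_{1/2}}\leq2C_*e_u(0,1)^4$.

For the function $u$ of Theorem~\ref{main}, apply this in finitely many balls of radius $1/4$ centred in $B_{1/2}$. It follows that $[u]_{B_{1/2}}\leq CE^4$. On the $j$th sheet $|A|\leq|D^2u^j|$, and the area element is at most $2$. This proves (ii), and completes the proof of Theorem~\ref{main}.
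\end{proof}

\appendix
\section{Sharpness of the exponents}\label{app}
We start from a standard Weierstrass example, which also appears in \cite{Sta}:
$$w\mapsto(t,z)=\big(\tfrac43\Re w^3,\ w^2-\tfrac12\bar w^4\big).$$
This map is harmonic and weakly conformal, so it parametrises a stationary surface in $\R\times\mathbb C$. Near the origin, $\zeta=w^2$ is a smooth function of $z$, with $\zeta=z+O(|z|^2)$. The surface is therefore the union of the graphs of $\pm f$, where $f=\frac43|\Re\zeta(z)^{3/2}|$. Let $M$ be its product with $\R^{n-2}$, and near the origin set
$$V=\lfloor Q/2\rfloor\,|M|+\big(Q-2\lfloor Q/2\rfloor\big)\,|\{t=0\}| .$$

This varifold is stationary. Its regular part is stable, since the vertical component of the upward normal is a positive Jacobi field. The graphs of $f$, $-f$ and $0$ meet only over $\{f=0\}$, and there all $Q$ sheets meet. So every classical singularity has density $Q$. Large dilations of $V$ about the origin therefore belong to $\SQ$ and satisfy \eqref{hyp}, with $E$ as small as we please.

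The tangent cone at the origin is the horizontal plane with multiplicity $Q$. The left hand side of the first estimate in \eqref{MWest} is comparable to $\rho$ as $\rho\downarrow0$. Hence that estimate fails for every $\alpha>1/2$. Likewise the exponents in \eqref{A1}--\eqref{A3} cannot be increased, since $|Df|$ is comparable to $|z|^{1/2}$ off $\{f=0\}$.

Finally, $|A|$ is comparable to $|z|^{-1/2}$ on the regular part of $M$ near the origin. Thus $\Lambda^4\|V\|(\{|A|>\Lambda\})$ is bounded away from zero as $\Lambda\to\infty$, and $\int|A|^4\,d\|V\|=\infty$.

\end{document}
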